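\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\rb}{\overline\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
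\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\len}{length}

\begin{document}
\title{Infinitely many non-self-dual\\automorphic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
We prove that $\GL_3$ over $\Q$ has infinitely many cohomological cusp forms
which are not self-dual up to twist, no two of them being twists of each other
(Theorem \ref{gl3}). They are attached to an explicit family of surfaces. We also
obtain infinitely many cohomological cusp forms with the largest possible
monodromy on $\GL_n$ over $\Q(i)$, for infinitely many $n$ (Theorem \ref{gln}).
Both results come from an automorphy lifting theorem which needs neither
self-duality nor an adequate residual image (Theorem \ref{lift}).

The first non-self-dual cohomological forms on $\GL_3$ were found by computer by
Ash, Grayson and Green \cite{AGG}. Van Geemen and Top \cite{vGT} matched a form
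of level $128$ numerically with a motive. Greni\'e \cite{Gre} showed that
finitely many Frobenius elements, all of them already checked, suffice to
identify the two Galois representations. Ito, Koshikawa and Mieda \cite{IKM}
completed the proof once the representation on the automorphic side had been
constructed. This method requires the cusp form to be known in advance. To our
knowledge only finitely many twist classes of such forms were known, all by
computation. The infinite families of Ramakrishnan and Wang \cite{RW}, in even
dimension, are inductions or tensor products.

We start from the motive instead, and use two ideas. The first is that certain
non-self-dual hypergeometric motives descend to $\Q$ when the parameter lies on a
torus of norm one, and are congruent to symmetric squares modulo $7$.
Hypergeometric families and their congruences have been used for modularity
before, notably in \cite{Dar,HSBT}. The second is a new kind of Taylor--Wiles
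place, at which the residual Frobenius is arbitrary. The rest of the lifting
argument follows Calegari--Geraghty \cite{CG}, Taylor \cite{Tay} and
\cite{ACC,BCGNT}. The lifting theorems of \cite{ACC,MT,BCGNT} assume an enormous
or adequate image, a scalar element on which the mod $p$ cyclotomic character is
not trivial, and $p>n$. We remove the first two assumptions, and also the third in
the ordinary case, at the cost of a mild condition in characteristic zero.

\section{The result}
\subsection{Setup}
We write $\Gamma_F$ for the absolute Galois group of $F$ and $\epsilon$ for the
cyclotomic character, whose Hodge--Tate weight is $-1$. Frobenius elements are
geometric, and $q_v$ is the norm of a place $v$. Fix
$\iota:\overline\Q_p\simeq\mathbf C$. Let $F$ be totally real or CM and let $\pi$
be a regular algebraic cuspidal representation of $\GL_n(\mathbf A_F)$. We denote by
$r_\iota(\pi)$ its Galois representation, normalized as in \cite{ACC}. We say that
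$\pi$ has weight zero if it has the infinitesimal character of the trivial
representation. In this paper \emph{automorphic} means isomorphic to
$r_\iota(\pi)$ with $\pi$ of weight zero. Automorphy passes up and down solvable
Galois extensions of such fields, as long as the representation stays irreducible
\cite[Proposition 6.5.13]{ACC}.

\begin{defn}
A representation of $\Gamma_{F_v}$, $v\mid p$, is \emph{ordinary} if it is de Rham
and upper triangular, with diagonal
$1,\epsilon^{-1},\dots,\epsilon^{1-n}$ on an open subgroup of inertia.

Two crystalline representations of weights $0,\dots,n-1$ \emph{connect} if they
have the same reduction and lie on the same geometric component of its
crystalline lifting ring \cite[\S1.4]{BLGGT}.

A mod $p$ representation of $\Gamma_F$ is \emph{decomposed generic} if there is a
prime $l\ne p$, totally split in $F$, such that at every $v\mid l$ it is unramified
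and the Frobenius eigenvalues satisfy $a_i/a_j\neq l$ for $i\ne j$.
\end{defn}

\subsection{Construction}\label{constr}
Let $\alpha,\beta\in(\frac1M\Z/\Z)^n$, with $\alpha_i\neq\beta_j$ for all $i,j$. For
$t\ne0,1$ consider the variety
$$x_1\cdots x_n=t,\qquad x_j\neq1,\qquad
y^M=\prod_jx_j^{M\alpha_j}(1-x_j)^{M(\beta_j-\alpha_j)}$$
over $\Q(\zeta_M)$, with its action of $\Z/M$. Fix a faithful character of this
group and a place $\lambda$ of $\Q(\zeta_M)$. The corresponding eigenspaces in the
$\lambda$-adic $H^{n-1}_c$ form the hypergeometric sheaf $\HH(\alpha,\beta)$.

A $\Z/M$-torsor over a variety gives one over any Weil restriction of that
variety, by pushing out along the trace. We call it the norm. Geometrically it is
the sum of the conjugates of the torsor.

\medskip\noindent\emph{A family over $\Q$.}
Let $K=\Q(\sqrt{-7})$, let $\mathbf U$ be its torus of norm one and let
$C=\Q(\zeta_7)^+$. The group $\mathbf U[7]$ is $\mu_7$ twisted by the quadratic
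character of $K$, so it is constant over $C$. Thus $[7]:\mathbf U\to\mathbf U$ is a
$\Z/7$-torsor over $C$, and we take its norm over
$\mathrm{Res}_{C/\Q}\mathbf U$. Over $\overline\Q$ this torus has coordinates
$x_1,x_2,x_3$. An element of $\Gamma_\Q$ permutes them, and also inverts them if
it is not trivial on $K$. For $s\in\Q$ we obtain a surface over $\Q$ whose
geometric equations are $x_j\ne1$ and
\begin{equation}\label{surface}
x_1x_2x_3=t:=\frac{s+\sqrt{-7}}{s-\sqrt{-7}},\qquad y^7=x_1x_2^2x_3^4,\qquad
w^2=\sqrt{-7}\,(s-\sqrt{-7})\prod_j(1-x_j).
\end{equation}
Indeed $t\in\mathbf U(\Q)$, and the last function is Galois invariant because
$\prod(1-x_j^{-1})=-t^{-1}\prod(1-x_j)$. The \emph{constant} group $\Z/14$ acts on
this surface, so the eigenspace $V_{s,\lambda}\subset H^2_c$ is a representation of
$\Gamma_\Q$. Omitting the factor $\sqrt{-7}(s-\sqrt{-7})$ gives a model $\HH$ over $K$
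of $\HH(\alpha,\beta)$, where $\alpha=(\frac17,\frac27,\frac47)$ and
$\beta=\alpha+\frac12$. The restriction of $V_{s,\lambda}$ to $\Gamma_K$ is a
quadratic twist of the stalk $\HH_t$. We write $V_s$ for $V_{s,\lambda}$ with
$\lambda\mid7$.

\medskip\noindent\emph{Families over $\Q(i)$.}
The norm from $\Q(\zeta_{12})$ to $\Q(i)$ of $y^{12}=1-x$ is geometrically
$y^{12}=(1-x_1)(1-x_2)^5$. Taking $m$ copies gives a model $\HH^{(m)}$ over $\Q(i)$ of
$\HH(\alpha,\beta)$, where $n=2m$, $\alpha=0$, and $\beta$ consists of $\frac1{12}$ and
$\frac5{12}$, each $m$ times. For a prime $p$ and $s\in\Q$, let $W_s$ be the stalk of
$\HH^{(p)}$ at $t=(s+i)/(s-i)$, for a place $\lambda\mid p$.

\subsection{Main result}
\begin{thm}\label{gl3}
There are an integer $a$ and a thin set $\Omega\subset\Q$ such that, for every
$s\in7^a\Z_{(7)}$ outside $\Omega$, the representation $V_s$ is automorphic and has
Zariski dense image in $\GL_3$. These representations lie in infinitely many twist
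classes.

In particular there are infinitely many twist classes of cuspidal representations
$\pi$ of $\GL_3(\mathbf A_\Q)$ of weight zero such that $\pi^\vee$ is not a twist
of $\pi$.
\end{thm}

\begin{thm}\label{gln}
Let $p\equiv1\pmod{12}$ be a prime and let $n=2p$. For all integers $s$ with
$p\mid s^2+1$, outside a thin set, the representation $W_s$ of $\Gamma_{\Q(i)}$ is
automorphic, and the Zariski closure of the image of $W_s\oplus W_s^c$ contains
$\SL_n\times\SL_n$, where $c$ is complex conjugation. These representations lie in
infinitely many twist classes.
\end{thm}

\begin{thm}\label{lift}
Let $F$ be an imaginary CM field, $n\geq2$ and $p\geq5$ a prime with $\zeta_p\notin F$.
Put $F_\infty=F(\zeta_{p^\infty})$. Let $\rho:\Gamma_F\to\GL_n(\overline\Q_p)$ be
continuous and unramified almost everywhere. Let $r=r_\iota(\pi)$ be automorphic
with $\overline r\simeq\rb$. Assume that:
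\begin{enumerate}
\item $\rb$ is decomposed generic, and is absolutely irreducible on
$\Gamma_{F_\infty}$;
\item the $\sigma$ such that $r(\sigma)$ has $n$ distinct eigenvalues are dense in
$\Gamma_{F_\infty}$;
\item one of the following holds:
\begin{itemize}
\item[\upshape(ord)] $\pi$ is $\iota$-ordinary and $\rho$ is ordinary at all $v\mid p$;
\item[\upshape(cris)] $p>n$ and, for all $v\mid p$, $\pi_v$ is unramified and the
restrictions of $\rho$ and $r$ to $\Gamma_{F_v}$ are crystalline and connect.
\end{itemize}
\end{enumerate}
Then $\rho$ is automorphic.
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item Theorem \ref{gl3} applies to a positive proportion of the rational numbers,
ordered by height. We do not compute $a$. The forms give infinitely many
non-self-dual eigenclasses, up to twist, in the cuspidal cohomology of congruence
subgroups of $\SL_3(\Z)$.
\item In Theorem \ref{gln} none of $\pi^\vee$, $\pi^c$, $\pi^{c\vee}$ is a twist of
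$\pi$. So no twist of $\pi$ comes from $\Q$, or from an orthogonal, symplectic or
unitary group by the standard transfer. Here $p$ divides $n$ and the residual
representation is induced from an extension of degree $p$.
\item We do not treat the family of \cite{vGT}, nor dimensions greater than $3$ over
$\Q$.
\end{itemize}
\end{rem}

\section{Auxiliary places}
In this section and the next one $p\geq5$, and $\OO$ is the ring of integers of a
large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

At an auxiliary place we shall allow the ramification $\Sigma=1+z\Phi$, where $\Phi$
is Frobenius, $\Sigma$ generates inertia and $z$ is a parameter. If the residual
Frobenius has repeated eigenvalues, we have no bound for the homology at Iwahori
level as the place varies, and so we cannot patch it. Proposition \ref{local}
avoids this by deforming the unramified level itself.

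\subsection{The local result}\label{locsec}
Let $A$ be an Artinian local $\OO$-algebra with residue field $k$ and $\m_A^N=0$, and
let $z\in\m_A$. Let $F_v$ be a local field whose residue field $k_v$ has
$q\equiv1\pmod{p^{2N}}$ elements. Put $G=\GL_n(F_v)$ and $G_0=\GL_n(\OO_{F_v})$. Let
$\Iw$ be the Iwahori subgroup and $\Iw'$ the kernel of
$\Iw\to\Delta:=(k_v^\times\otimes\Z/p^N)^n$.

The Hecke algebra of $\Iw'$ over $A$ has a basis $T_w$ indexed by
$(\Z^n\times\Delta)\rtimes S_n$. One has $T_wT_{w'}=T_{ww'}$ when lengths add. For a
simple affine reflection $w$ with coroot $h$ one has
$T_w^2=q+T_w\sum_{a\in k_v^\times}T_{h(a)}$, see \cite{Vig}. In $A$ we have $q=1$, and
the sum vanishes because each term occurs $(q-1)/p^N$ times. The Hecke algebra is
therefore the group algebra of $(\Z^n\times\Delta)\rtimes S_n$. For $\Iw$ this is
the degeneration used in \cite[\S5]{KT}.

Fix a Frobenius lift $\phi$ and an element $\sigma$ of inertia generating its maximal
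pro-$p$ quotient. Let $x_i$ and $t_i$ be the Hecke operators obtained by putting the
corresponding elements of $F_v^\times$ in the $i$-th diagonal position. Set
$$Z=A[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n},\qquad D=\prod_{i<j}(x_i-x_j)^2\in Z.$$
Since $(1+zx_i)^{p^N}=1$, the operators $t_i(1+zx_i)^{-1}$ define a new action of
$\Delta$ on $A[G/\Iw']$. Modulo $\m_A$ it is the usual action, so $A[G/\Iw']$ is free
over $A[\Delta]$ for the new action too. Let $I$ be the module of coinvariants. It
is free over $A$, we have $t_i=1+zx_i$ on it, and $I/zI=(A/z)[G/\Iw]$. The group
$S_n$ still acts on $I$. We define
$$\VV=I^{S_n}.$$
It has commuting actions of $G$ and $Z$.

\begin{lem}\label{building}
We have $H^0(S_n,k[G/\Iw])=k[G/G_0]$ and $H^1(S_n,k[G/\Iw])=0$.
\end{lem}
\begin{proof}
The module is a direct sum, indexed by $G/G_0$, of copies of the space $\mathcal F$ of
functions on the chambers of the building of $\GL_n(k_v)$. For the $i$-th simple
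reflection $w_i$, the operator $1+w_i$ sums a function over each $i$-panel. As
$q+1=2$ is invertible, a function is fixed by $w_i$ exactly when it is constant on
the $i$-panels. The building is connected, which gives $H^0$.

Consider an extension of $k$ by $\mathcal F$ and a lift $e$ of $1$. For a set $J$ of at
most two simple reflections, the group they generate has order prime to $p$. So it
fixes $e+f_J$ for some $f_J\in\mathcal F$. For $i$-adjacent chambers put
$d(c,c')=f_{\{i\}}(c')-f_{\{i\}}(c)$. If $i\in J$ then $f_J-f_{\{i\}}$ is fixed by
$w_i$, so $d(c,c')=f_J(c')-f_J(c)$. Hence $d$ has sum zero on each closed gallery
contained in a residue of rank at most two. Buildings are simply $2$-connected
\cite[Theorem 4.3]{Ron}, so $d$ has sum zero on every closed gallery. Thus
$d(c,c')=f(c')-f(c)$ for some $f\in\mathcal F$. Each $f-f_{\{i\}}$ is constant on
$i$-panels, and so $e+f$ is invariant.
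\end{proof}

\begin{prop}\label{local}
\begin{enumerate}
\item $\VV$ is flat over $A$ and $\VV/z\VV=(A/z)[G/G_0]$. On this quotient the
elementary symmetric functions of the $x_i$ act as the standard unramified Hecke
operators.
\item Multiplication by $D$ on $\VV$ factors through $I$, by maps of $Z[G]$-modules.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{building} and induction on the length, $H^1(S_n,I\otimes_AP)=0$ for
every finite $A$-module $P$. So the functor $P\mapsto(I\otimes_AP)^{S_n}$ is exact. It
is therefore $\VV\otimes_A-$, and $\VV$ is flat. For $P=A/z$ the invariants are
computed as in the lemma. The assertion about Hecke operators is the usual
compatibility of the Bernstein and Satake isomorphisms, with $q=1$.

Put $b=x_1^{n-1}x_2^{n-2}\cdots x_{n-1}\prod_{i<j}(x_i-x_j)$. Then
$\sum_{w\in S_n}w(b)=D$. So the map $I\to\VV$, $f\mapsto\sum_ww(bf)$, restricts to $D$
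on $\VV$.
\end{proof}

\begin{rem}
To first order, $\VV$ is a self-extension of $k[G/G_0]$, that is, a class of degree one
in Venkatesh's derived Hecke algebra \cite{Ven}.
\end{rem}

\subsection{Choice of the places}
Let $F,\rho,r$ be as in Theorem \ref{lift}, with values in $\GL_n(\OO)$. Let $S$ be a
finite set of finite places containing those above $p$ and those where $\rho$ or $r$
ramifies. Let $\ad=M_n(k)$ be the adjoint module. The trace makes it self-dual, even
if $p\mid n$.

\begin{lem}\label{detect}
If $\kappa\in H^1(\Gamma_F,\ad(1))$ is not zero, then
$\Tr(\kappa(\tau)\rb(\tau))\neq0$ for some $\tau\in\Gamma_{F_\infty}$.
\end{lem}
\begin{proof}
Otherwise the lift $(1+\varepsilon\kappa)\rb$ of $\rb|_{\Gamma_{F_\infty}}$ to the dual
numbers has constant trace. A lift of an absolutely irreducible representation is
determined by its trace \cite{Car}, so $\kappa$ restricts to zero on
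$\Gamma_{F_\infty}$. It then comes from $H^1(\mathrm{Gal}(F_\infty/F),k(1))$, which
vanishes since $\zeta_p\notin F$.
\end{proof}

A place $v\notin S$ has \emph{level $N$} if it is unramified and of degree one over
$\Q$, and $q_v\equiv1\pmod{p^{2N}}$. Choose $\phi_v,\sigma_v$ as above and put
$g_v=\rb(\phi_v)$. Let $L_v\subset H^1(\Gamma_{F_v},\ad)$ consist of the classes $c$ with
$c(\sigma_v)\in kg_v$. It contains the unramified classes with codimension one. Its
orthogonal consists of the unramified $\kappa$ with $\Tr(\kappa(\phi_v)g_v)=0$. For a
set $Q$ of such places we thus have a Selmer group and its dual:
\begin{align*}
\Sel_Q&=\{c\in H^1(\Gamma_{F,S\cup Q},\ad):\ c_v=0\ (v\in S),\ c_v\in L_v\ (v\in Q)\},\\
\Sel_Q^*&=\{\kappa\in H^1(\Gamma_{F,S},\ad(1)):\ \Tr(\kappa(\phi_v)g_v)=0\ (v\in Q)\}.
\end{align*}
Put $d=[F:\Q]/2$. If $\Sel_Q^*=0$, the Greenberg--Wiles formula gives
\begin{equation}\label{GW}
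\dim\Sel_Q+\sum_{v\in S}h^0(\Gamma_{F_v},\ad)-1=|Q|-n^2d.
\end{equation}
We call $v\in Q$ \emph{free} if $c\mapsto c(\phi_v)$ maps $\Sel_Q$ onto
$\ad/(\phi_v-1)\ad$. This property persists when $Q$ is enlarged.

\begin{prop}\label{places}
For each $N$ there is a set $Q_N$ of places of level $N$, of distinct residue
characteristics, such that $\Sel^*_{Q_N}=0$ and every place of $Q_N$ is free. The
cardinality of $Q_N$ and the valuations of the discriminants $\disc r(\phi_v)$ of
the characteristic polynomials, for $v\in Q_N$, can be bounded independently of $N$.
\end{prop}
\begin{proof}
Each place will be chosen by prescribing the values at Frobenius of $\rb$ and of a
bounded number of cocycles. These values will be attained on a coset of an open
subgroup of bounded index in $\Gamma_{F_\infty}$. The compact $p$-adic Lie group
$r(\Gamma_{F_\infty})$ has only finitely many such cosets. By Condition 2 each of them
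contains an element whose discriminant has bounded valuation. Chebotarev's theorem
then gives infinitely many places of level $N$ with the prescribed values and with
that bound.

By Lemma \ref{detect} we can choose $P_0$ with $\Sel^*_{P_0}=0$. By Burnside's theorem we
can add disjoint sets $P_1$ and $P_2$ of $n^2$ places each, such that
$(g_u)_{u\in P_i}$ is a basis of $\ad$. For $u\in P_1\cup P_2$, formula (\ref{GW}) gives
$c_u\in\Sel_{P_0\cup\{u\}}$ with $c_u(\sigma_u)=g_u$.

Let $v\in P=P_0\cup P_1\cup P_2$ and let $\kappa\in H^1(\Gamma_{F,S\cup\{v\}},\ad(1))$ be
non-zero. The number of such pairs is bounded. Choose $i\in\{1,2\}$ with
$v\notin P_i$, and $\tau$ as in Lemma \ref{detect}. Consider
$\tau'=\tau\prod_{u\in P_i}\sigma_u^{e_u}$ with $e_u\in\{0,1\}$. Then $\rb$ and $\kappa$
have the same values at $\tau'$ as at $\tau$, whereas
$$c_u(\tau')=c_u(\tau)+e_u\,\rb(\tau)g_u\rb(\tau)^{-1}.$$
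The determinant of these $n^2$ vectors has degree at most one in each $e_u$, and the
coefficient of $\prod e_u$ is not zero. So they form a basis of $\ad$ for some choice
of the $e_u$. Add a place whose Frobenius gives the same values as $\tau'$. It is free
thanks to the $c_u$, and $\kappa$ fails the dual local condition there.

Let $Q_N$ consist of $P$ and of all the places added in this way. For $v\in P$ the
dual Selmer group remains zero when the condition at $v$ is dropped. By Poitou--Tate
duality $\Sel_{Q_N}\to L_v$ is surjective, so $v$ is free too.
\end{proof}

\section{Proof of the lifting theorem}
\subsection{Reductions and local rings}
We make a solvable CM base change as in \cite[\S\S6.5--6.6]{ACC} and
\cite[\S3]{BCGNT}. We take it linearly disjoint from the field cut out by $\rb$ and
$\epsilon$, and split at a prime witnessing decomposed genericity. The hypotheses are
preserved, and we may assume the following.
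\begin{itemize}
\item Outside $p$, both $\rho$ and $\pi$ are unramified away from a $c$-stable set $R$.
At $v\in R$, $\rb$ is trivial, $\rho$ is unipotently ramified, $\pi_v$ has an Iwahori
fixed vector, and $q_v-1$ is divisible by a power of $p$ greater than $n$.
\item The prime $p$, the primes below $R$ and the primes ramified in $F$ each split in
some imaginary quadratic subfield of $F$. Moreover $d>1$.
\item In case (ord), at each $v\mid p$: $\rb$ is trivial, $[F_v:\Q_p]>n(n+1)/2+1$, the
diagonal of $\rho$ is $(\epsilon^{1-i})$ on all of inertia, and $\pi_v$ has an ordinary
Iwahori fixed vector.
\item In case (cris), any two $p$-adic places of the maximal totally real subfield
have total local degree less than $d/2$.
\end{itemize}
As $\zeta_p\notin F$, there are two further places of degree one, of distinct large
residue characteristics, with $q_v\not\equiv1\pmod p$. Let $S$ consist of these, their
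conjugates, $R$ and the $p$-adic places. Let $U$ be the level which is pro-$v$ Iwahori
at the two extra places, Iwahori at $R$ and, in case (ord), at $p$, and maximal
elsewhere. It is neat. We write $X_U$ for the locally symmetric space of level $U$.

For $v\in R$ choose distinct characters $\chi_{v,1},\dots,\chi_{v,n}$ of $k_v^\times$ of
$p$-power order. The letter $\theta$ will denote either this family $\chi$ or the trivial
family $1$.

In case (cris) let $\Lambda=\OO$ and, for $v\mid p$, let $R_v$ be the crystalline lifting
ring of weights $0,\dots,n-1$. In case (ord) let $\Lambda_v$ be the Iwasawa algebra of
$(\OO_{F_v}^\times/\text{torsion})^n$ and $\Lambda=\widehat\otimes_{v\mid p}\Lambda_v$.
Consider lifts $\varrho$ together with characters $\psi_i$, equal on inertia to
$\epsilon^{1-i}$ times the $i$-th universal character, such that
$$\det(X-\varrho(g))=\prod_i(X-\psi_i(g)),\qquad
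(\varrho(g_1)-\psi_1(g_1))\cdots(\varrho(g_n)-\psi_n(g_n))=0$$
identically. Let $R_v$ be the image of the lifting ring over $\Lambda_v$ in the ring
representing these data. For the other $v\in S$ let $R_v$ be the full lifting ring. Put
$R_{\rm loc}=\widehat\otimes_{v\in S}R_v$. Let $X^\theta\subset\Spec R_{\rm loc}$ be the
closed set where inertia at each $v\in R$ has characteristic polynomial
$\prod_i(X-\theta_{v,i})$. The sets $X^1$ and $X^\chi$ have the same special fibre. Put
$$b=\dim\Lambda+n^2|S|+n(n-1)d.$$

\begin{lem}\label{comp}
Every component of $X^1$ through $r$ has dimension at most $b$. Let $\eta$ be the
generic point of one of dimension $b$. Then there are a point $\eta'\in X^1$
specializing to $\rho$, a point $\eta''\in X^\chi$, and points $\xi,\xi'$ of the special
fibre with the following property. The points $\eta,\eta',\eta''$ have characteristic
zero. The only proper generization of $\xi$ is $\eta$ in $X^1$ and $\eta''$ in $X^\chi$.
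The only proper generization of $\xi'$ is $\eta'$ in $X^1$ and $\eta''$ in $X^\chi$.
\end{lem}
\begin{proof}
After enlarging $\OO$, all local components and all components of their special fibres
are geometrically irreducible. Their completed products are then irreducible, so we may
argue place by place.

For $v\in R$ the locus of type $\chi$ is irreducible, of dimension $1+n^2$, with generic
point of characteristic zero. All components of the locus of type $1$ have this
dimension and characteristic, and each component of the special fibre lies in only one
of them. See \cite[Proposition 3.1]{Tay}, and \cite[\S3]{Th12} when $p\leq n$. We use the
component given by $\eta$ and one through $\rho$, and a component of the special fibre
of each.

At each other place we use the same component $Y_v$ for $\eta,\eta',\eta''$. It must
contain $\rho$, and its special fibre must have a component lying on no other component
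of $\Spec R_v$.

In case (cris), for $v\mid p$, the generic fibre is regular and the components have
dimension $1+n^2+[F_v:\Q_p]n(n-1)/2$. Let $Y_v$ be the unique component through $r$. It
contains $\rho$ by hypothesis. The special fibre of $R_v$ is generically reduced because
$p>n$ \cite[\S1.2]{BCGNT}, and this gives the second requirement.

In case (ord) exactly one component $Y_v$ dominates $\Spec\Lambda_v$, and it has
dimension $1+n^2+[F_v:\Q_p]n(n+1)/2$. The others have dimension smaller by at least two,
and lie over the locus where two of the $\psi_i$ agree on inertia. This is
\cite[Proposition 6.2.12]{ACC}, whose proof uses no relation between $p$ and $n$. Both
requirements follow.

At the remaining places take the unramified locus, of dimension $1+n^2$. If
$\mathfrak i$ is its ideal and $\Phi$ is the universal arithmetic Frobenius, the tame
relation gives $\det(\mathrm{Ad}\,\Phi-q_v)\,\mathfrak i\subset\mathfrak i^2$. So this
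locus is open in $\Spec R_v$ wherever the determinant is not zero. That holds at $r$
since $\pi_v$ is generic, and at the generic point of its special fibre since $q_v\ne1$
in $k$.
\end{proof}

\subsection{Complexes}
Take the sets $Q_N$ of Proposition \ref{places} and a non-principal ultrafilter on the
integers $N$. We may suppose that $|Q_N|=h$ is constant, and we index each $Q_N$ by the
same set. Put
$$A_\infty=\Lambda[[z_v:v\in Q_N]],\qquad A_N=A_\infty/\m_{A_\infty}^N.$$
Let $\mathcal M_N^\theta$ be the restricted tensor product over $A_N$ of the following
representations of the groups $\GL_n(F_v)$:
\begin{itemize}
\item at $v\in Q_N$, the module $\VV_v$ of Section \ref{locsec}, with parameter $z_v$;
\item at $v\in R$, the compact induction of $\theta_v$ from the Iwahori subgroup;
\item at $v\mid p$ in case (ord), the compact induction of the universal character from
the group of integral matrices which are upper triangular modulo a large power of $v$;
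\item elsewhere, $A_N[\GL_n(F_v)/U_v]$.
\end{itemize}
Let $\T_N$ be the commutative $A_N$-algebra generated by the unramified Hecke operators
outside $S\cup Q_N$ and by the algebras $Z_v$, $v\in Q_N$. It contains $D=\prod D_v$. We
normalize Hecke operators on homology as the transposes of those on cohomology. Let $\m$
be the maximal ideal attached to $\rb$. In case (ord), localization at $\m$ will include
localization at the residual ordinary $U_p$-eigenvalues of $\pi$. With a free resolution
$P_\bullet$ of $\Z$ over $\Z[\GL_n(F)]$, define
$$C_N^\theta=(P_\bullet\otimes_{\GL_n(F)}\mathcal M_N^\theta)_\m.$$

This is a complex of flat $A_N$-modules, and $C_N^1/\varpi=C_N^\chi/\varpi$. Let
$A_\infty\to\OO$ be the augmentation which kills the $z_v$. Proposition \ref{local}(1)
shows that $C_N^1\otimes_{A_\infty}\OO$ computes $H_*(X_U,\OO/\varpi^N)_\m$, compatibly with
Hecke operators. In case (ord) we also use that ordinary parts do not depend on the power
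of $v$ chosen above \cite[\S5.2]{ACC}. Hence $C_N^\theta$ has a minimal model which is a
complex of free modules of ranks $\dim H_i(X_U,k)_\m$. \emph{These ranks do not depend on
$N$.}

\begin{lem}\label{galois}
There are an integer $\delta$ independent of $N$ and ideals
$\mathfrak b_N^\theta\subset\T_{N,\m}$ such that $(D\mathfrak b_N^\theta)^\delta$ kills
$C_N^\theta$ up to homotopy, and such that $\rb$ has a lift $\varrho$ over
$\T_{N,\m}/\mathfrak b_N^\theta$ with the following properties. It is unramified outside
$S\cup Q_N$, where its Frobenius polynomials are the Hecke polynomials. At $v\mid p$ it
comes from $R_v$. At $v\in R$ inertia has characteristic polynomial
$\prod(X-\theta_{v,i})$. At $v\in Q_N$, for $j\in\Z$ and $e\in\{0,1\}$,
\begin{equation}\label{charpoly}
\det\bigl(X-\varrho(\phi_v^j\sigma_v^e)\bigr)=\prod_i\bigl(X-x_i^j(1+z_vx_i)^e\bigr).
\end{equation}
\end{lem}
\begin{proof}
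Let $U'$ be the level obtained by taking $\Iw'$ at $Q_N$, the pro-$v$ Iwahori at $R$ and,
in case (ord), the matrices which are unipotent upper triangular modulo the chosen power
of $v\mid p$. Consider the algebra acting on $R\Gamma(X_{U'},\OO)_\m$ which is generated by
the unramified operators, the torus operators $t_{v,i}(a)$ for $a\in F_v^\times$ and
$v\in R\cup Q_N$, and in case (ord) the diamond and $U_p$-operators.

We quote local--global compatibility. Modulo an ideal whose exponent of nilpotence is
bounded in terms of $n$ and $d$, this algebra carries a lift of $\rb$, unramified outside
$S\cup Q_N$, with the expected Frobenius polynomials. At $v\in R\cup Q_N$ an element of the
Weil group corresponding to $a\in F_v^\times$ has characteristic polynomial
$\prod(X-|a|^{1-i}t_{v,i}(a))$ \cite[Theorem 3.1.1]{ACC}. At $p$ the lift satisfies the
conditions defining $R_v$, by \cite[Theorem 5.5.1]{ACC} in case (ord) and
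\cite[Theorem 1.3]{CN} in case (cris). These theorems require $\rb$ to be irreducible and
decomposed generic, and $F$ to be as arranged above. They do not require $p>n$, nor any
condition on $\rb(\phi_v)$.

Let $C'$ be defined like $C_N^\theta$, with $I_v$ in place of $\VV_v$. Its coefficient module
is the module of coinvariants of $A_N[\GL_n(\mathbf A_F^\infty)/U']$ under a finite abelian
group, over whose group ring that module is free. The action is the natural one twisted by
$\theta$, by the universal character and by the $1+z_vx_i$. Modulo $\m_{A_N}$ the complex
$C'$ computes homology at a neat level, so $H_i(C')=0$ for $i>\dim X_U$. The
Hochschild--Serre spectral sequence therefore filters each $H_i(C')$ in a bounded number of
steps. On each graded piece the Hecke action factors through the algebra above, tensored
with $A_N$, and the twisted action of the finite group is trivial.

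Let $\mathfrak b_N^\theta$ be the kernel of the map from $\T_{N,\m}$ to that algebra modulo
these relations and modulo the nilpotent ideal. A bounded power of $\mathfrak b_N^\theta$
kills $H_*(C')$. The lift has its traces in $\T_{N,\m}/\mathfrak b_N^\theta$, so it descends
to this ring \cite{Car}, and it has the stated properties. By Proposition \ref{local}(2),
multiplication by $D$ on $C_N^\theta$ factors through $C'$. So a bounded power of
$D\mathfrak b_N^\theta$ kills $H_*(C_N^\theta)$. Finally, a product of $1+\dim X_U$
endomorphisms which vanish on homology is zero in the derived category.
\end{proof}

\subsection{Patching}
\begin{proof}[Proof of Theorem \ref{lift}]
\emph{Step 1: passage to the limit.}
Let $S_\infty$ be the power series ring over $A_\infty$ in $n^2|S|-1$ framing variables, and
$\mathfrak a$ the kernel of its augmentation to $\OO$. Since $A_\infty$ is compact, the
matrices of differentials, chain maps and homotopies on the minimal models converge along
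the ultrafilter. After extending scalars we get perfect complexes $C^1$ and $C^\chi$ over
$S_\infty$, on which the ultraproduct of the $\T_{N,\m}$ acts up to homotopy. Let $T$ be the
finite commutative $S_\infty$-algebra generated by this action on $C^1\oplus C^\chi$. We have
a $T$-equivariant equivalence $C^1/\varpi\simeq C^\chi/\varpi$, and $C^1/\mathfrak a$ computes
$H_*(X_U,\OO)_\m$.

Let $R_N$ represent the deformations of $\rb$ which are unramified outside $S\cup Q_N$, are
framed at $S$ and come from $R_v$ at $v\mid p$, together with free variables $z_v$. It is an
algebra over $R_{\rm loc}$. After choosing a universal lift it is also an algebra over
$S_\infty$. Its embedding dimension is bounded, so the completion $\RR'$ of the ultraproduct
of the $R_N$ is Noetherian. The images of $\phi_v$ and $\sigma_v$ give matrices $\Phi_v$ and
$\Sigma_v$ over $\RR'$. They commute, because $q_v$ tends to $1$ in $\Z_p$. Put
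$$\RR=\RR'/(\text{entries of }\Sigma_v-1-z_v\Phi_v,\text{ for all }v).$$
A tangent vector of $\RR$ relative to $R_{\rm loc}$ is given, for almost all $N$, by a class in
$\Sel_{Q_N}$ and a framing. By (\ref{GW}) these vectors form a space of dimension
$g=h-n^2d$. Choose a surjection
$$R_\infty=R_{\rm loc}[[u_1,\dots,u_g]]\longrightarrow\RR.$$
We keep the notation $X^\theta,\eta,\xi,\dots$ for the inverse images in $\Spec R_\infty$ and
their generic points. Observe that
\begin{equation}\label{dim}
b+g=\dim S_\infty-l_0,\qquad l_0=nd-1.
\end{equation}

Let $\overline T$ be the reduced quotient of $T$ defining the closure of $\{D\neq0\}$. The two
lifts of Lemma \ref{galois} glue, again by \cite{Car}, to a lift modulo
$\mathfrak b_N^1\cap\mathfrak b_N^\chi$. The limit of these ideals vanishes in $\overline T$. We
get a map $\RR'\to\overline T$. It is surjective, since $\T_N$ is generated over $A_N$ by
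coefficients of characteristic polynomials.

At a point where $D\ne0$, the matrix $\Phi_v$ has distinct eigenvalues $x_i$, and $\Sigma_v$ is
diagonal in the same basis, with entries $y_i$ say. By (\ref{charpoly}) we have
$\sum x_i^jy_i=\sum x_i^j(1+z_vx_i)$ for all $j$, so $y_i=1+z_vx_i$. Thus
$$\Spec\overline T\subset\Spec\RR\subset\Spec R_\infty.$$
Moreover, where $D\neq0$, the support of $H_*(C^\theta)$ lies in $X^\theta$.

\medskip\noindent\emph{Step 2: the component of $r$.}
The representation $\pi$ contributes to $H_*(X_U,\OO)_\m[1/p]$. It gives a point $x$ of
$\Spec T$ above $\mathfrak a$, in the support of $H_*(C^1)$. The bound on discriminants in
Proposition \ref{places} gives $D(x)\ne0$.

As $\rb$ is irreducible, $H_*(X_U,\OO)_\m[1/p]$ is cuspidal and lies in $l_0+1$ consecutive
degrees \cite[Theorem 2.4.10]{ACC}. Complete $C^1$ at $\mathfrak a$ and take the summand
belonging to $x$. It has a free model in these $l_0+1$ degrees, over a regular local ring. Its
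support has codimension at least $l_0$, by Lemma \ref{comp} and (\ref{dim}). By
\cite[Lemma 6.2]{CG} such a complex has homology in a single degree, and the codimension is
exactly $l_0$.

For a complex $C$ and a prime $\mathfrak q$ of $T$ write
$e(C,\mathfrak q)=\sum(-1)^i\len H_i(C)_{\mathfrak q}$, when the lengths are finite. We have found
a component of $X^1$ through $x$, of dimension $b+g$, whose generic point $\eta$ lies in
$\Spec\overline T$ and satisfies $e(C^1,\eta)\neq0$. Take $\eta',\eta'',\xi,\xi'$ from Lemma
\ref{comp}.

\medskip\noindent\emph{Step 3: $D$ does not vanish at $\xi$ or $\xi'$.}
The closure of $\eta$ contains the fibre $B=\Spec k[[u_1,\dots,u_g]]$ over the closed point of
$R_{\rm loc}$. So $B$ is a closed subscheme of $\Spec\RR$, and its tangent space is the relative
tangent space of $\RR$. Consider the map $(u,\gamma)\mapsto\gamma\Phi_v(u)\gamma^{-1}$, from the
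formal product of $B$ with $\GL_n$ at the identity, to $\GL_n$ over $k$. Since $v$ is free, this
map is surjective on tangent spaces. It is therefore formally smooth, and $\disc\Phi_v$ is not
zero on $B$. So $D=\prod\disc\Phi_v$ is not zero on $B$. The closures of $\xi$ and $\xi'$ contain
$B$, and hence any lift of $D$ to $R_\infty$ is non-zero at $\xi$ and at $\xi'$.

\medskip\noindent\emph{Step 4: change of component.}
This is Taylor's argument in the form of \cite[\S6.3]{ACC}. If a finite $T_\xi$-module $P$ is
supported on $\{\xi,\eta\}$, then by d\'evissage
$$\len(P/\varpi P)-\len P[\varpi]=\len(P_\eta)\cdot\len\bigl(T_\xi/(\eta,\varpi)\bigr).$$
By Steps 1 and 3 and Lemma \ref{comp}, this formula and its analogues apply to the homology of
$C^1$ and of $C^\chi$, at $\xi$ and at $\xi'$. We obtain in turn
\begin{multline*}
e(C^1,\eta)\ne0\ \Longrightarrow\ e(C^1/\varpi,\xi)=e(C^\chi/\varpi,\xi)\neq0\
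\Longrightarrow\ e(C^\chi,\eta'')\neq0\\
\Longrightarrow\ e(C^\chi/\varpi,\xi')=e(C^1/\varpi,\xi')\neq0\
\Longrightarrow\ e(C^1,\eta')\ne0.
\end{multline*}
So the closure of $\eta'$ lies in $\Spec\overline T$ and in the support of $H_*(C^1)$.

The representation $\rho$, with $z_v=0$ and with the framing variables equal to zero, defines a
point of $\Spec\RR$ above $\mathfrak a$. Local components are stable under change of framing, so
this point lies in the closure of $\eta'$. It is thus in the support of $H_*(C^1)$, and by
Nakayama's lemma in that of $H_*(C^1/\mathfrak a)$. The Hecke eigenvalues of $\rho$ therefore
occur in $H_*(X_U,\OO)_\m[1/p]$, and they come from a cuspidal representation of weight zero.
\end{proof}

\section{Application to the two families}
\subsection{Structure of hypergeometric sheaves}
We use Levelt's theorem \cite[\S3]{BH}, whose proof is valid over any field. Suppose that
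$A,B\in\GL_n$ have coprime characteristic polynomials and that $A-B$ has rank at most one. Then
they act absolutely irreducibly, and they are simultaneously conjugate to the companion matrices
of these polynomials. Also, by Schur's lemma, two sheaves which are geometrically isomorphic and
geometrically absolutely irreducible differ by a character of the Galois group of the ground
field.

\begin{prop}\label{hyp}
Let $\lambda\mid\ell$.
\begin{enumerate}
\item The eigenspaces in Section \ref{constr} vanish in degrees other than $n-1$. The sheaf
$\HH(\alpha,\beta)$ is lisse, tame and of rank $n$ on $\Gm-\{1\}$ over $\Z[\zeta_M,1/M\ell]$. Its
geometric monodromy is a Levelt pair $A,B$, given by loops at $0$ and $\infty$. Up to Galois
conjugation their eigenvalues are the $e^{2\pi i\alpha_j}$ and the $e^{2\pi i\beta_j}$.
\item Suppose that, for every $u\in(\Z/M)^\times$, the sets $u\alpha$ and $u\beta$ lie in disjoint
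arcs of $\mathbf R/\Z$. Then the stalks are de Rham of weights $0,\dots,n-1$.
\item For the models of Section \ref{constr}, the semi-simplified Weil representation of a stalk
at a finite place $v$ is independent of $\lambda$, even for $v\mid\ell$.
\item Let $v\nmid M$ be a place of a field containing $\zeta_M$, with $v(t)>0$. Up to roots of
unity, the Frobenius eigenvalues of the stalk at $t$ are the
$$q_v^e\prod_jJ(\alpha_j-a,\beta_j-\alpha_j),$$
where $J$ is the Jacobi sum, $a$ runs over the distinct $\alpha_j$, and $0\leq e<\mathrm{mult}(a)$.
If $v(t)<0$ the same holds with $a$ running over the $\beta_j$.
\end{enumerate}
\end{prop}
\begin{proof}
The sheaf is a convolution of $n$ sheaves of rank one, and (1) is \cite[Theorem 8.4.2]{Katz} in
positive characteristic. Each convolution is the cohomology of a tame sheaf on
$\mathbf P^1-\{0,1,t,\infty\}$. It is therefore lisse over the whole base and commutes with base
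change.

For (2), Fedorov's formula \cite[Theorem 1]{Fed} says that the Hodge numbers are $n$ consecutive
ones. The variety has dimension $n-1$, so they occupy the positions $0,\dots,n-1$.

Consider the alternating trace of an element of the Weil group times an automorphism of finite
order. For smooth proper varieties it is independent of $\ell$, including $v\mid\ell$. This is
Ochiai's theorem, in the form given in \cite[\S3.3]{IKM}. Equivariant compactification and
induction on the dimension extend it to compact supports. With the vanishing in (1) this gives (3).

For (4) we may take $v\nmid\ell$. By tameness the eigenvalues are, up to roots of unity, those of
Frobenius on the nearby cycles at $0$ of the sheaf over the residue field. Twist by the Kummer
sheaf $x^{-a}$. As $A$ is a companion matrix, the unipotent part is one Jordan block, with
Frobenius eigenvalues $cq_v^e$, where $c$ is the eigenvalue on the invariant line. This line injects
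into $H^1_c(\Gm,-)$ of the twisted sheaf. By the K\"unneth formula that space is a line, on which
Frobenius acts by the product of Jacobi sums, up to sign. The argument at $\infty$ is the same.
\end{proof}

The hypothesis of (2) holds for $\HH^{(m)}$ because $\alpha=0$. It holds for $\HH$ because
$\pm(\frac17,\frac27,\frac47)$ lies in an arc of length $\frac37<\frac12$.

For $\HH$ and $\HH^{(p)}$ the Zariski closure of the geometric monodromy contains $\SL_n$. Indeed no
non-zero translation preserves $\alpha$, and neither $\alpha$ nor $\beta$ is a coset of
$\frac1n\Z/\Z$. The two sets do not interlace, and no reflection of $\mathbf R/\Z$ preserves both. The
assertion then follows from \cite[\S\S4--5 and Theorem 6.5]{BH}.

Finally we use Hilbert irreducibility in the following form \cite[\S10.6]{Ser}. Let $\mathcal G$ be a
lisse $\ell$-adic sheaf on an open part of the $s$-line over $\Q$. For $s$ outside a thin set, the
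image of $\Gamma_{\Q(\zeta_{\ell^\infty})}$ on $\mathcal G_s$ contains the geometric monodromy group.

\subsection{Dimension three}
\begin{lem}\label{seven}
There are a finite extension $K'/\Q_7$ and a two-dimensional crystalline representation $r_0$ of
$\Gamma_{K'}$, of weights $0,1$ and with trivial reduction, such that $V_s|_{\Gamma_{K'}}$ is
crystalline and connects to $\Sym^2r_0$ for all $s$ sufficiently close to $0$ in $\Q_7$.
\end{lem}
\begin{proof}
We first take $\lambda\mid2$. Let $\nu$ be the relevant character of order $7$ of a finite field
containing $\zeta_7$. Modulo $\lambda$ the quadratic character is trivial, so the trace of Frobenius
on $\HH_t$ is
$$\sum_{x_1x_2x_3=t,\ x_j\neq1}\nu(x_1x_2^2x_3^4)=\nu(t)+\nu(t)^2+\nu(t)^4.$$
The equality follows by inclusion and exclusion, since the sums in which at most one $x_j$ is set
equal to $1$ vanish. So over $\Q(\zeta_7)$ the semi-simplified reduction of $\HH$ is a sum of three
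distinct Kummer characters. An element which sends $\zeta_7$ to $\zeta_7^2$ permutes them cyclically.
Its characteristic polynomial has the form $X^3-c$, which is separable.

The inertia group of $\Q_7(\sqrt{-7})$ contains such an element. By Proposition \ref{hyp}(3) it has
distinct eigenvalues on the Weil--Deligne representation of $V_s$ at $7$. It commutes with the
monodromy operator, which must therefore vanish. Now $\Q_7$ has finitely many extensions of each
degree. So there is a field $K'$ over which a stable lattice in $V_{s,\lambda}$ is trivial modulo $4$
for every $s$. The inertia of $K'$ then acts unipotently. By Proposition \ref{hyp}(3) again, every
$V_s$ is crystalline over $K'$.

Next consider $s=0$, that is $t=-1$. Let $j(t)=1/t$. As $\beta=\alpha+\frac12$, Levelt's theorem gives
a perfect geometric pairing of $\HH$ with $j^*\HH$, with values in the quadratic Kummer sheaf. It is
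unique up to a scalar. Hence the Galois action and the exchange of the two factors preserve it up to
scalars. At the fixed point $t=-1$ it is symmetric or alternating, and it is symmetric since the rank
is odd. So $V_0|_{\Gamma_K}$ is a character times a representation into $\SO_3$. The weights show that
this character is $\epsilon^{-1}$ on an open subgroup of inertia at $7$.

A crystalline representation lifts through a central isogeny to a crystalline one, after a finite
extension, if its Hodge cocharacter lifts \cite{Win}. Apply this to $\GL_2\to\SO_3\times\Gm$. After
enlarging $K'$ we find that $V_0$ is an unramified twist of $\Sym^2r_0$, with $r_0$ as in the statement
and with all reductions trivial. After a further enlargement neither this twist nor the choice of
lattice affects the component \cite[\S1.4]{BLGGT}.

By Krasner's lemma $V_s|_{\Gamma_{K'}}$ tends to $V_0|_{\Gamma_{K'}}$, in suitable bases, as $s$ tends to
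$0$. The generic fibre of the crystalline lifting ring is a finite disjoint union of closed components.
So the component of $V_s$ is eventually that of $V_0$. A continuity argument of this kind is used in
\cite{BCGNT} for the Dwork family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gl3}]
Modulo $1-\zeta_7$ the Levelt pair of $\HH$ has polynomials $(X-1)^3$ and $(X+1)^3$. It is thus conjugate
to
$$A=\Sym^2\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B=-\Sym^2\begin{pmatrix}1&0\\2&1\end{pmatrix},$$
for which $A^{-1}B$ is a reflection. The projective geometric monodromy is $\PSL_2(\F_7)$. Its normalizer
in $\PGL_3$ preserves its unique invariant conic. By Tate's lifting theorem, $\overline V_s$ is therefore a
twist of $\Sym^2\overline r_1$ for some $\overline r_1:\Gamma_\Q\to\GL_2(\overline\F_7)$.

Take $s$ as in Lemma \ref{seven} and outside a thin set. Then the projective image of $\overline r_1$
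contains $\PSL_2(\F_7)$, and this remains true over every solvable extension. The Zariski closure of the
image of $V_s$ contains $\SL_3$, and it is $\GL_3$ since the determinant has weight $3$. Complex
conjugation exchanges the Hodge types $(2,0)$ and $(0,2)$, so it is not scalar on $V_s$. Thus
$\overline r_1$ is odd. By Serre's conjecture \cite{KW} it comes from a newform, which can be taken of
weight $2$.

Choose a solvable Galois CM field $F$, not containing $\zeta_7$, with the following properties. Its
$7$-adic places are split over the maximal totally real subfield, and its completions there contain $K'$.
The representation $\overline r_1|_{\Gamma_F}$ is unramified outside $7$. Both $\overline r_1$ and
$\overline V_s$ are trivial at the $7$-adic places.

Two-dimensional potentially crystalline representations of weights $0,1$ are potentially diagonalizable
\cite[Lemma 4.4.1]{GK}. So $r_0$ is, and the newform is potentially diagonalizable or ordinary at $7$. We
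apply \cite[Theorem 4.4.1]{BLGGT} in dimension $2$. It produces a polarized automorphic lift with
prescribed potentially diagonalizable local components, since $7>2(2+1)$ and $\overline r_1$ is irreducible
over $F(\zeta_7)$. We get an automorphic lift $r_1$ of $\overline r_1|_{\Gamma_F}$, of level prime to $7$,
which connects to $r_0$ at one place of each conjugate pair above $7$.

Let $r$ be $\Sym^2r_1$, twisted by a Teichm\"uller character so that
$\overline r=\overline V_s|_{\Gamma_F}$. It is automorphic by Gelbart--Jacquet. By Lemma \ref{seven} it
connects to $V_s$ at the chosen places. It does so at their conjugates too. Indeed $V_s$ extends to
$\Gamma_\Q$, and $r_1^c$ is a twist of $r_1^\vee$, hence of $r_1$, the latter twist being unramified and
residually trivial at $7$.

The representation $r_1$ is irreducible, not induced, and has distinct weights. So its monodromy contains
$\SL_2$, and this gives Condition 2 of Theorem \ref{lift}. Some element of $\Gamma_{F(\zeta_7)}$ has order
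$3$ in $\PSL_2(\F_7)$, and so has distinct eigenvalues on $\overline V_s$. A rational prime with this
Frobenius shows that $\overline V_s|_{\Gamma_F}$ is decomposed generic. It is also irreducible over
$F_\infty$. By case (cris) of Theorem \ref{lift}, $V_s|_{\Gamma_F}$ is automorphic. By solvable descent so is
$V_s$.

Let $l\equiv1\pmod7$ be a prime. The complement of a thin set satisfies weak approximation, so we can also
require that $t$ have valuation $1$ at a place above $l$. Inertia at $l$ then acts through a non-scalar
element, by Proposition \ref{hyp}(1). As $l$ is arbitrarily large, we obtain infinitely many projective
representations. Finally, a three-dimensional representation with dense image is not a twist of its dual.
\end{proof}

\subsection{Dimension $2p$}
\begin{proof}[Proof of Theorem \ref{gln}]
Now let $K=\Q(i)$, $t=(s+i)/(s-i)$ and $L=K(u)$ with $u^p=t$. All conjugates of $u$ have absolute value
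$1$, so $L$ is a CM field. The valuation of $t$ is positive at one $p$-adic place of $K$ and negative at the
other.

\medskip\noindent\emph{The congruence.}
Let $[p]$ be the $p$-th power map of $\Gm$. If $f$ and $g$ are the Levelt polynomials of $\HH^{(1)}$, then
$[p]_*\HH^{(1)}$ is given by a Levelt pair with polynomials $f(X^p)$ and $g(X^p)$. Since
$p\equiv1\pmod{12}$, these are congruent modulo $\lambda$ to the coprime polynomials $f^p$ and $g^p$ of
$\HH^{(p)}$. So $\overline W_s$ is a twist of $\Ind_L^K\overline\HH{}^{(1)}_u$, and the geometric monodromy
modulo $\lambda$ is absolutely irreducible.

The elliptic curve
$$E_u:\ y^2=x^3-\frac{3x-2}{1-u}$$
has invariant $j=1728/u$. Its monodromy is unipotent at $0$, of order $4$ at $1$, and of projective order $3$
at $\infty$. By Levelt's theorem $\HH^{(1)}$ is a twist of $H^1(E_u)$ by a character. So $\overline W_s$ is
induced from a twist of $H^1(E_u,\F_p)$.

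\medskip\noindent\emph{Images.}
Push these sheaves, and the constant sheaf, forward to the $s$-line over $\Q$, and apply Hilbert
irreducibility for $\ell=3$ and $\ell=p$. In particular $[L:K]=p$. Over $\overline\Q(u)$ the $2p$ embeddings of
$L$ give $p$ pairs of sheaves, with parameters $\zeta_p^ju$ and $(\zeta_p^ju)^{-1}$. A loop $\gamma_j$ around
$u=\zeta_p^{-j}$ acts only on the $j$-th pair, and has projective order $2$ on both members. So the
geometric monodromy contains $\prod_jN_j$, where $N_j$ is the normal closure of $\gamma_j$ in the monodromy
of the $j$-th pair.

Modulo $3$, the element $\prod\gamma_j$ has distinct eigenvalues on all the conjugates of $E_u[3]$. Hence
$E_u[3]$ is decomposed generic over $L$. Its image over $L(\zeta_3)$ is $\SL_2(\F_3)$, which is absolutely
irreducible, and $\zeta_5\notin L$. Under these three conditions an elliptic curve over a CM field is modular
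\cite[Theorem 6.1]{CN}.

Modulo $\lambda$, the two members of a pair have projective monodromy $\PSL_2(\F_p)$. The loop at $0$ has
order $p$ on one and order $3$ on the other. By Goursat's lemma $N_j$ contains $\SL_2(\F_p)^2$. It also
contains a pair of reflections, and hence $(\gamma,\gamma)$ for every $\gamma$ of determinant $\pm1$. There
are $p-2$ separable quadratic polynomials over $\F_p$ which are monic with constant term $1$, and $(p-1)/2$
irreducible ones with constant term $-1$. They are pairwise coprime. Using $p$ of them we get an element of
$\prod N_j$ with $2p$ distinct eigenvalues on both $\overline W_s$ and $\overline W{}_s^c$. So Condition 1 of
Theorem \ref{lift} holds for $\overline W_s$.

In characteristic zero the same loops show that the monodromy of $\Ind_L^KH^1(E_u)$ contains $(\SL_2)^p$.
The loop at $t=0$ is unipotent on $\HH^{(p)}$ and has two different eigenvalues on the conjugate family. So,
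by Goursat's lemma, the monodromy of $W_s\oplus W_s^c$ contains $\SL_n\times\SL_n$.

\medskip\noindent\emph{Ordinarity.}
We apply Proposition \ref{hyp}(4) at $v\mid p$, measuring slopes so that $q_v$ has slope $1$. If $v(t)>0$ the
Jacobi sums are roots of unity and the slopes are $0,\dots,2p-1$. If $v(t)<0$ the two products are, up to
roots of unity, the $p$-th powers of $J(-\frac1{12},\frac5{12})$ and of its complex conjugate. These two Jacobi
sums have product $p$, and $p$ splits completely in $\Q(\zeta_{12})$, so their slopes are $0$ and $1$ in some
order. Again the slopes are $0,\dots,2p-1$. They are equal to the Hodge--Tate weights. So the steps of the slope
filtration are weakly admissible, and $W_s$ is ordinary.

The curve $E_u$ is potentially multiplicative at the $p$-adic places with $v(u)>0$. At the others
$j\equiv0$, so it is potentially ordinary because $p\equiv1\pmod3$.

\medskip\noindent\emph{An automorphic lift.}
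Choose a solvable Galois CM extension $F/K$ such that $X^p-t$ splits in every $p$-adic completion of $F$. We
take it linearly disjoint from $L$ and from the field cut out by $\overline W_s$ and $\epsilon$, and we keep a
prime witnessing decomposed genericity totally split. From each conjugate pair of $p$-adic places of $F$ take
one, and let $w_1,\dots,w_p$ be the places of $LF$ above it. As $LF$ is CM, it has an algebraic Hecke character
$\psi$ of weight $2(j-1)$ at $w_j$ and $2(p-j)$ at $w_j^c$. Multiplying $\psi$ by a character of finite order, we
may assume that
$$r=\Ind_{LF}^F\bigl(H^1(E_u)\otimes\psi\bigr)$$
lifts $\overline W_s|_{\Gamma_F}$.

Over $F(\zeta_p)$ the induction is cyclic and irreducible. So $r$ is automorphic, by \cite{AC} and solvable
descent, say $r=r_\iota(\pi)$. At $v\mid p$ its weights and its slopes are $0,\dots,2p-1$. Local--global
compatibility up to semi-simplification \cite{Var}, applied to another member of the compatible system, shows
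that $\pi_v$ is a subquotient of a principal series with these slopes. This means that $\pi$ is $\iota$-ordinary
\cite[Lemma 2.5]{Th15}.

Passing to commutators removes $\psi$, so the Zariski closure of the image under $r$ of any open subgroup of
$\Gamma_{F_\infty}$ contains $(\SL_2)^p$. An element $\sigma\in\Gamma_{F_\infty}$ either fixes the $p$ blocks or
permutes them cyclically. In the first case $r(\sigma)(\SL_2)^p$ plainly contains elements with distinct
eigenvalues. In the second its characteristic polynomials are the $X^{2p}+aX^p+a_0$, with $a_0\neq0$ fixed and $a$
arbitrary, and most of these are separable. This gives Condition 2.

By case (ord) of Theorem \ref{lift} and solvable descent, $W_s$ is automorphic. At each prime $l\nmid6p$ dividing
$s^2+1$, the inertia at one place above $l$ acts through a non-trivial unipotent element. As $l$ can be
arbitrarily large, there are infinitely many twist classes.
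\end{proof}

\end{document}
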